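\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\End}{L^4_tL^\infty_x}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\title{The endpoint Strichartz estimate on the line:\\ an inverse theorem and the existence of maximisers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a solution of the free Schr\"odinger equation on the line can be large in the endpoint Strichartz norm $\End$ only if its datum correlates with a Gaussian, with polynomial bounds. It follows that the endpoint estimate has maximisers, and that the remainder in the linear profile decomposition is small in the endpoint norm. Earlier results of this kind rest on interpolation and exclude the endpoint. We also obtain a weighted estimate of Mizohata--Takeuchi type with no $\eps$-loss.
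\end{abstract}

\section{Introduction}

For $f\in L^2(\R)$, let
\[
Uf(t,x):=\frac1{\sqrt{2\pi}}\int_\R e^{i(x\xi-t\xi^2/2)}\hat f(\xi)\,d\xi
\]
be the solution of $i\partial_tu+\frac12\partial_x^2u=0$ with datum $f$. It satisfies the Strichartz estimates \cite{GV}
\begin{equation}\label{str}
\|Uf\|_{L^q_tL^r_x}\lesssim\|f\|_2,\qquad \frac2q+\frac1r=\frac12,\quad 4\le q\le\infty .
\end{equation}
Our subject is the endpoint $(q,r)=(4,\infty)$. Let $\mathcal G$ be the set of $L^2$-normalised Gaussians $e^{-a_2x^2+a_1x+a_0}$, where $a_j\in\mathbb C$ and $\operatorname{Re}a_2>0$, and put
\[
\Gamma(f):=\sup_{g\in\mathcal G}|\langle f,g\rangle| .
\]
A \emph{symmetry} is a composition of translations, modulations, $L^2$-normalised dilations, multiplications by unimodular constants and time translations $f\mapsto Uf(t_0,\cdot)$. Symmetries preserve $\Gamma$ and both sides of \eqref{str}. They act transitively on $\mathcal G$.

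\begin{thm}\label{main}
There are absolute constants $C>0$ and $\theta\in(0,1)$ such that for all $f\in L^2(\R)$,
\begin{equation}\label{inv}
\|Uf\|_{\End}\le C\,\Gamma(f)^{\theta}\|f\|_2^{1-\theta}.
\end{equation}
\end{thm}

\begin{cor}\label{cor}
For all $f\in L^2(\R)$, with $I$ ranging over bounded intervals,
\[
\|Uf\|_{\End}\lesssim\|Uf\|_{L^6_{t,x}}^\theta\|f\|_2^{1-\theta},\qquad
\|Uf\|_{\End}\lesssim\Big(\sup_I|I|^{-1/2}\int_I|\hat f|\Big)^\theta\|f\|_2^{1-\theta}.
\]
\end{cor}

To see this, let $g_0(x)=\pi^{-1/4}e^{-x^2/2}$. H\"older's inequality in $\langle f,g_0\rangle=\int_0^1\langle Uf(t),Ug_0(t)\rangle\,dt$, together with the symmetries, gives $\Gamma(f)\lesssim\|Uf\|_{L^6_{t,x}}$. The second bound follows from $|\langle f,g\rangle|\le\int|\hat f||\hat g|$.

\begin{rem}
The analogue of Theorem \ref{main} fails at the Keel--Tao endpoint $L^2_tL^{2d/(d-2)}_x$ in dimensions $d\ge3$ \cite{KT}. Take $J^{-1/2}$ times the sum of $J$ time translates of a Gaussian, and let the gaps between the times tend to infinity. The $L^2$ norm of the datum tends to $1$, and the endpoint norm of the solution stays bounded below independently of $J$. The $L^p_{t,x}$ norm with $p=2+4/d$, which dominates $\Gamma$, tends to a constant multiple of $J^{1/p-1/2}$.
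\end{rem}

Refinements of Strichartz estimates go back to Bourgain \cite{Bou} and to Moyua, Vargas and Vega \cite{MVV}. They lead to the profile decompositions of Merle and Vega \cite{MV} in the plane, Carles and Keraani \cite{CK} on the line, and B\'egout and Vargas \cite{BV} in higher dimensions. On the line, these results refine the $L^6_{t,x}$ estimate. Interpolation with the two ends of \eqref{str} then gives a refinement for every $4<q<\infty$, but it gives nothing at $q=4$. To our knowledge, no inequality like \eqref{inv} was known there. By Corollary \ref{cor}, the remainder in the decomposition of \cite{CK}, which is bounded in $L^2$ and has small evolution in $L^6_{t,x}$, also has small evolution in $\End$.

Our starting point, a linearised $TT^*$ argument, follows Guo's work \cite{Guo} on Carleson operators with fractional monomial phases, which builds on Stein and Wainger \cite{SW}. Guo linearises a supremum and estimates the kernel of $TT^*$ after removing two small sets. The first is a neighbourhood of the diagonal. The second is a set on which the phase is nearly stationary. The trivial bound is used on both, and oscillation is used elsewhere.

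We linearise the supremum in $x$ by a measurable function $X(t)$. The kernel of $TT^*$ is then
\begin{equation}\label{K}
K(t,s)=\frac{1}{\sqrt{2\pi i(t-s)}}\exp\Big(\frac{i(X(t)-X(s))^2}{2(t-s)}\Big).
\end{equation}
Its modulus does not depend on $X$, so no pointwise gain is possible. We expand $K$ in wave packets instead. Our second small set consists of the pairs of points on the graph of $X$ that are joined by a heavy tube. Refined decoupling \cite{GIOW} takes the place of van der Corput's lemma, and the Furstenberg set estimate of Orponen and Shmerkin \cite{OS} shows that the second set is small.

The closest earlier work is that of Wu \cite{Wu}. He combined refined decoupling with a Furstenberg estimate to improve on the bilinear theory for the broad part of the extension operator on one-dimensional subsets of a ball of radius $R$, with a loss $R^\eps$. Proposition \ref{bil} below is a bilinear relative of his theorem, with a much smaller gain. In its proof, Lemma \ref{light} is a form of an estimate of Carbery, Iliopoulou and Wang \cite{CIW}, and Lemma \ref{crucial} follows the thin tubes argument of Orponen, Shmerkin and Wang \cite{OSW}.

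Since \eqref{inv} is scale invariant, it tolerates no loss depending on $R$. Even a fixed constant lost at each step of an induction on scales would be too much. The main new step is the recursion \eqref{rec}, in which the constant is exactly one.

\subsection{Maximisers}

Let $S:=\sup\{\|Uf\|_{\End}:\|f\|_2=1\}$. Kunze \cite{Kun} proved that \eqref{str} has a maximiser for $(q,r)=(6,6)$, and Shao \cite{Shao} did so for all non-endpoint pairs in every dimension. Gaussians are known to be maximisers for $(6,6)$ \cite{Fos,HZ} and for some other pairs, such as $(8,4)$ \cite{BBCH,Car}. We settle the existence problem at the endpoint.

\begin{thm}\label{max}
Suppose that $\|f_n\|_2=1$ and $\|Uf_n\|_{\End}\to S$. After a symmetry is applied to each $f_n$, a subsequence converges in $L^2$. In particular, the supremum $S$ is attained.
\end{thm}

\begin{rem}
These maximisers are not Gaussians. This is seen from a second variation in Hermite functions $h_j$, a standard device (see \cite{GN}) for which we claim no novelty. By the lens transform,
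\[
\|Uf\|_{\End}^4=\int_{-\pi/2}^{\pi/2}\|e^{i\tau(\partial_x^2-x^2)/2}f\|_\infty^4\,d\tau .
\]
This equals $1$ for $f=h_0=g_0$. For $f=h_0+sh_3$, the modulus of the evolution is at least $g_0(x)|1+s\cos(3\tau)(2x^3-3x)/\sqrt3|$. Taking $x=-\sqrt3\,s\cos3\tau$ shows that the integral is at least $1+3s^2+O(s^4)$. Since $\|f\|_2^4=(1+s^2)^2$, we get $S>1$. We do not determine $S$, and our value of $\theta$ is not explicit.
\end{rem}

\subsection{Connection with weighted estimates of Mizohata--Takeuchi type}

A \emph{line} is a function $\ell(t)=b+vt$, and $v$ is its slope. Given a measurable $X:\R\to\R$ and a measurable set $E$, write
\[
E[\ell,r]:=\{t\in E:|X(t)-\ell(t)|\le r\}.
\]
Estimates of Mizohata--Takeuchi type bound a weighted $L^2$ norm of a free wave by the mass that the weight gives to tubes. Those in \cite{CIW,Wu} lose a small power of the frequency. For measures carried by graphs over the time axis, we have a bound that is independent of the frequency.

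\begin{thm}\label{MT}
There is an absolute constant $\kappa>0$ with the following property. Let $E\subset[0,1]$ and $X$ be measurable, and put $m:=\sup_\ell|E[\ell,1]|$. Then, with $f$ ranging over Schwartz functions,
\[
m\lesssim\sup_{\|f\|_2=1}\int_E|Uf(t,X(t))|^2\,dt\lesssim m^\kappa .
\]
\end{thm}

\noindent{\bf Organisation of the paper.} Theorem \ref{main} is proved in Section \ref{s2}, Theorem \ref{max} in Section \ref{s3}, and Theorem \ref{MT} in Section \ref{s4}.

\medskip
\noindent{\bf Notation.} We write $A\lesssim B$ if $A\le CB$, where $C$ is absolute unless stated otherwise. For a kernel $H$, the norm of the associated operator $L^2(E_2)\to L^2(E_1)$ is $\|H\|_{E_1,E_2}$, and $\|H\|_E:=\|H\|_{E,E}$. The Fourier transform is unitary.

\section{Proof of Theorem \ref{main}}\label{s2}

In the first subsection we reduce the theorem to a bound for $\|K\|_E$ in terms of the mass of tubes. In the second we obtain that bound by iterating a bilinear estimate at one scale. The third contains the proof of the bilinear estimate.

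\subsection{Strategy of the proof}

By density we may assume that $\hat f\in L^1\cap L^2$, so that $Uf$ is continuous. Given $X$, put $Tf(t):=Uf(t,X(t))$. For a function $\psi$ whose supremum and total variation are $O(1)$, define
\[
K_\psi(t,s):=\lim_{L\to\infty}\frac1{2\pi}\int_{-L}^Le^{i((X(t)-X(s))\xi-(t-s)\xi^2/2)}\psi(\xi)\,d\xi .
\]
Thus $K_1=K$.

\begin{lem}\label{small}
\begin{enumerate}
\item[(a)] We have $|K_\psi(t,s)|\lesssim|t-s|^{-1/2}$, and $\|K_\psi\|_E\lesssim|E|^{1/2}$. The restriction of $K_\psi$ to any measurable subset of $\{|t-s|\le\rho\}$ has norm $O(\rho^{1/2})$.
\item[(b)] Let $M\ge\lambda\ge1$. If $|X|\le\lambda$ on $E\subset[0,1]$ and $\psi$ vanishes on $[-M,M]$, then $\|K_\psi\|_E\lesssim(\lambda/M)^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
The pointwise bound is van der Corput's lemma \cite[Chapter VIII]{Stein}, and it is uniform in $L$. The rest of (a) follows from Schur's test.

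In (b), the region $|t-s|\le4\lambda/M$ is covered by (a). Outside it, the derivative of the phase is monotone in $\xi$ and has size at least $M|t-s|/2$ for $|\xi|\ge M$. Hence
\[
|K_\psi(t,s)|\lesssim(M|t-s|)^{-1}\lesssim(\lambda M)^{-1/2}|t-s|^{-1/2},
\]
and Schur's test applies again.
\end{proof}

Let $B$ be $\R$ or $\{|\xi|>M\}$, and let $|E|<\infty$. The $TT^*$ argument, applied with frequencies truncated to $[-L,L]$ and followed by dominated convergence, gives
\begin{equation}\label{TT}
\|Tf\|_{L^2(E)}^2\le\|K_{\one_B}\|_E\,\|f\|_2^2\qquad\text{if }\operatorname{supp}\hat f\subset\overline B .
\end{equation}
The following proposition is the core of the paper.

\begin{prop}\label{key}
There is an absolute constant $c\in(0,1)$ such that, if $E\subset[0,1]$ and $X$ is bounded on $E$, then for every $\Lambda\ge2$,
\[
\|K\|_E\lesssim\Lambda^{-c}+\sup_\ell|E[\ell,\Lambda]|^{1/2}.
\]
\end{prop}

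\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
Let $\|f\|_2=1$ and $F(t):=\sup_x|Uf(t,x)|$. Convolution with $|t|^{-1/2}$ maps the Lorentz space $L^{4/3,2}$ to $L^{4,2}$ \cite{ON}. By linearisation and $TT^*$, it follows that $\|F\|_{L^{4,2}}\lesssim1$. Hence
\[
\|F\|_4^4\lesssim\|F\|_{L^{4,\infty}}^2\|F\|_{L^{4,2}}^2\lesssim\|F\|_{L^{4,\infty}}^2 .
\]
It is therefore enough to show that $h|\{F>h\}|^{1/4}\lesssim\Gamma(f)^{2\theta}$ for every $h>0$. After a dilation we may assume that $|\{F>h\}|=1$. Then $h\lesssim1$.

Choose a set $E$ with $1/2\le|E|\le1$ and a bounded measurable function $X$ such that $|Tf|>h$ on $E$. By \eqref{TT}, $\|K\|_E\ge h^2/2$.

Partition $\R$ into intervals of length $L:=16h^{-4}$. The part of $K$ that joins distinct non-adjacent intervals is bounded pointwise by $L^{-1/2}$, so its norm on $L^2(E)$ is at most $h^2/4$. Consequently $\|K\|_{E\cap I}\ge h^2/12$ for some interval $I=[t_0,t_0+2L]$.

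Now replace $Uf(t,x)$ by $(2L)^{1/4}Uf(t_0+2Lt,(2L)^{1/2}x)$, which is a symmetry, and transform $X$ and $E\cap I$ accordingly. This multiplies the norm of $K$ by $(2L)^{-1/2}$. Keeping the same letters, we have
\[
E\subset[0,1],\qquad\|K\|_E\gtrsim h^4,\qquad|Tf|\ge1\text{ on }E .
\]
Apply Proposition \ref{key} with $\Lambda=C_1h^{-4/c}$, where $C_1$ is large. We obtain a line $\ell$ such that $E':=E[\ell,\Lambda]$ has measure $\gtrsim h^8$. After a translation and a modulation of $f$, we may assume that $\ell=0$.

For $M\ge\Lambda$, write $f=f_0+f_1+f_2$, where
\[
\hat f_0=e^{-\xi^2/M^4}\hat f,\qquad\hat f_1=(\hat f-\hat f_0)\one_{|\xi|\le M}.
\]
Each value $Uf_0(t,x)$ is a constant multiple of $M\langle f,g\rangle$ for some $g\in\mathcal G$. Also $\|f_1\|_2\le M^{-2}$ and $\|f_2\|_2\le1$, and $\hat f_2$ vanishes on $[-M,M]$. By \eqref{TT} and Lemma \ref{small},
\[
h^4\lesssim\|Tf\|_{L^2(E')}\lesssim M\,\Gamma(f)+M^{-2}+(\Lambda/M)^{1/4}.
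\]
Take $M=C_2\Lambda h^{-16}$ with $C_2$ large. The last two terms can then be absorbed, and $\Gamma(f)\gtrsim h^{20+4/c}$. This proves the theorem with $2\theta=(20+4/c)^{-1}$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

We use the following bilinear estimate, which is proved in the next subsection.

\begin{prop}\label{bil}
There is an absolute constant $\eps\in(0,1/20]$ with the following property. Let $0<\eta\le\eps$ and $\lambda\ge2$. Let $E_1,E_2\subset[0,1]$ be sets on which $|X|\le\lambda$, and suppose that
\begin{equation}\label{hyp}
\min_{i=1,2}\big|E_i[\ell,\lambda^{1-\eps}]\big|\le\lambda^{-\eta}\qquad\text{for every line }\ell .
\end{equation}
Then $\|K\|_{E_1,E_2}\lesssim_\eta\lambda^{-\eta/40}$.
\end{prop}

Fix $E$ and $X$ as in Proposition \ref{key}, and put
\[
\mathcal A(\lambda):=\sup_\ell\|K\|_{E[\ell,\lambda]},\qquad\eta:=\frac{\eps}{240},\qquad c:=\frac{\eta}{40}.
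\]
We claim that there are absolute constants $C$ and $\lambda_0$ such that
\begin{equation}\label{rec}
\mathcal A(\lambda)\le\mathcal A(\lambda^{1-\eps/4})+C\lambda^{-c}\qquad\text{for }\lambda\ge\lambda_0 .
\end{equation}

Let us first see that this suffices. By Lemma \ref{small}(a), we may assume that $\Lambda\ge\lambda_0$. Put $\lambda_j:=\Lambda^{(1-\eps/4)^{-j}}$, so that $\lambda_j\ge2^{j\eps/4}\Lambda$. Since $X$ is bounded, $\|K\|_E=\mathcal A(\lambda_j)$ for large $j$. Hence \eqref{rec} and Lemma \ref{small}(a) give
\[
\|K\|_E\le\mathcal A(\Lambda)+C\sum_{j\ge1}\lambda_j^{-c}\lesssim\sup_\ell|E[\ell,\Lambda]|^{1/2}+\Lambda^{-c}.
\]

To prove \eqref{rec}, consider a set $E'=E[\ell_*,\lambda]$. By \eqref{K}, subtracting a line from $X$ conjugates $K$ by a unimodular function. It also permutes the family of all lines. So we may assume that $|X|\le\lambda$ on $E'$. Put $w:=\lambda^{1-\eps}$.

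\medskip
\noindent\emph{Selection of lines.} Start with $E_0=E'$. As long as some line $\ell$ satisfies $|E_0[\ell,w]|>\lambda^{-\eta}$, remove $E_0[\ell,w]$ from $E_0$. The process stops after $n\le\lambda^\eta$ steps. It produces lines $\ell_1,\dots,\ell_n$ and a partition
\[
E'=E_0\cup E_1\cup\dots\cup E_n,
\]
where $E_i\subset E[\ell_i,w]$ for $i\ge1$, and $|E_0[\ell,w]|\le\lambda^{-\eta}$ for all $\ell$. By Proposition \ref{bil},
\begin{equation}\label{r1}
\|K\|_{E_0,E'}+\|K\|_{E'\setminus E_0,E_0}\lesssim\lambda^{-c}.
\end{equation}

\noindent\emph{Clusters.} Let $d(\ell,\ell'):=\max_{[0,1]}|\ell-\ell'|$. Join $i,j\in\{1,\dots,n\}$ by an edge if $d(\ell_i,\ell_j)\le\lambda^{1-\eps/2}$, and call the connected components of this graph clusters.

For large $\lambda$ we have $w+n\lambda^{1-\eps/2}\le\lambda^{1-\eps/4}$. So the union of the sets $E_i$ in one cluster lies in $E[\ell,\lambda^{1-\eps/4}]$ for some line $\ell$. The unions belonging to different clusters are disjoint. Thus the part of $K$ that joins each cluster to itself is block diagonal, and its norm is at most $\mathcal A(\lambda^{1-\eps/4})$.

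\medskip
\noindent\emph{Different clusters.} Let $i$ and $j$ lie in different clusters, and let $\ell$ be any line. Then $\ell$ is at distance at least $\frac12\lambda^{1-\eps/2}$ from one of $\ell_i$ and $\ell_j$, say from $\ell_i$. Since $\ell-\ell_i$ is affine,
\[
|E_i[\ell,w]|\le|\{t\in[0,1]:|\ell(t)-\ell_i(t)|\le2w\}|\lesssim\lambda^{-\eps/2}.
\]
For large $\lambda$, Proposition \ref{bil} therefore applies with $\eps/3$ in place of $\eta$. It gives $\|K\|_{E_i,E_j}\lesssim\lambda^{-\eps/120}$. The part of $K$ that joins different clusters is an $n\times n$ matrix whose blocks obey this bound. Its norm is $\lesssim n\lambda^{-\eps/120}\le\lambda^{-c}$.

Adding these two bounds to \eqref{r1} proves \eqref{rec}. \qed

\subsection{Proof of Proposition \ref{bil}}

For a line $\ell$, let $\ell^r:=\{(t,y):|y-\ell(t)|\le r\}$. A finite nonempty set $P\subset\R^d$ is a \emph{$(\Delta,s,A)$-set} if it is $\Delta$-separated and every ball of radius $r\ge\Delta$ contains at most $Ar^s\#P$ of its points. We need the case $s=1/2$, $t=1$ of \cite[Theorem 1.3]{OS}.

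\begin{thm}[Orponen--Shmerkin]\label{OS}
There is $\eps_0\in(0,1)$ such that the following holds for all small $\Delta>0$. Let $P\subset[0,1]\times[-1,1]$ be a $(\Delta,1,\Delta^{-\eps_0})$-set, and let $\HH$ be a finite family of lines with slopes in $[-1,1]$. Suppose that for each $p\in P$, the set of slopes of the lines $\ell\in\HH$ with $p\in\ell^\Delta$ contains a $(\Delta,\frac12,\Delta^{-\eps_0})$-set. Then $\#\HH\ge\Delta^{-1-\eps_0}$.
\end{thm}

The statement in \cite{OS} uses dyadic squares and tubes. One passes to the form above by an affine map and by replacing each line with $O(1)$ neighbouring dyadic tubes. This only decreases $\eps_0$.

We fix $\eps:=\eps_0/20$. In the rest of this section, constants may depend on $\eta$, and we may assume that $\lambda$ is large in terms of $\eta$. Choose powers of two $M\in[\lambda^{1+\eps},2\lambda^{1+\eps})$ and $\rho\in[m^{1/20},2m^{1/20})$, where $m:=\lambda^{-\eta}$. Put
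\[
\delta:=M^{-1},\qquad\Delta:=\delta^{1-\eps},\qquad\alpha:=\delta^{2\eps}.
\]
Then
\begin{equation}\label{par}
\delta^\eps\le m\le\rho\le1,\qquad\alpha\le\delta\lambda^{1-\eps}.
\end{equation}

\subsubsection{Expanding the kernel of $TT^*$}

Fix a real function $\chi\in C_c^\infty((-1,1))$ with $\sum_{n\in\Z}\chi(\xi-n)^2=1$, and let $\psi(\xi):=\sum_{|n|\le M}\chi(\xi-n)^2$. Then $1-\psi$ vanishes on $[-M,M]$ and has variation $O(1)$.

Partition $[0,1]$ into intervals of length $\rho$. Lemma \ref{small}(b) controls $K-K_\psi$. Lemma \ref{small}(a) controls the pairs of equal or adjacent intervals, which form the first small set. We get
\[
\|K\|_{E_1,E_2}\lesssim\lambda^{-\eps/2}+\rho^{1/2}+\rho^{-1}\max_{J_1,J_2}\|K_\psi\|_{E_1\cap J_1,E_2\cap J_2},
\]
where $J_1,J_2$ range over intervals of the partition at distance at least $\rho$. Fix such a pair. It suffices to prove that
\begin{equation}\label{goal}
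\|K_\psi\|_{E_1\cap J_1,E_2\cap J_2}\lesssim\rho^{-1}m^{1/6},
\end{equation}
because then $\|K\|_{E_1,E_2}\lesssim m^{1/2}+m^{1/40}+m^{1/15}$.

From now on we use the coordinates $(t,y)=(t,\delta x)$. Let $\mu_i$ be the image of Lebesgue measure on $E_i\cap J_i$ under the map $t\mapsto(t,\delta X(t))$. We identify $L^2(E_i\cap J_i)$ with $L^2(\mu_i)$. Both measures are carried by $[0,1]\times[-1,1]$ and have mass at most one. For every interval $I$ and every line $\ell$, we have
\begin{equation}\label{mu}
\mu_i(I\times\R)\le|I|,\qquad\min_{i=1,2}\mu_i(\ell^\alpha)\le m .
\end{equation}
The second bound follows from \eqref{hyp} and \eqref{par}.

Let $\mathcal L_r$ be the set of lines $b+vt$ with $b,v\in r\Z$, and let $r'\ge r$. Suppose that two points have $t$-coordinates at least $\rho$ apart. If both lie in $\ell^{r'}$, then the slope of $\ell$ is confined to an interval of length $4r'/\rho$. For each slope, the intercept is confined to an interval of length $2r'$. Integrating over the two points gives
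\begin{equation}\label{count}
\sum_{\ell\in\mathcal L_r}\mu_1(\ell^{r'})\mu_2(\ell^{r'})\lesssim\rho^{-1}(r'/r)^2 .
\end{equation}

To the line $\ell(t)=\delta k+\delta nt$, with $k,n\in\Z$, we attach the wave packet
\[
\phi_\ell(t,y):=\frac1{2\pi}\int e^{i((My-k)\xi-t\xi^2/2)}\chi(\xi-n)\,d\xi .
\]
It is bounded everywhere. Integration by parts shows that for every $N$,
\begin{equation}\label{decay}
|\phi_\ell(t,y)|\lesssim_N(1+\delta^{-1}|y-\ell(t)|)^{-N},\qquad|t|\le2 .
\end{equation}
By Parseval's identity for Fourier series, $K_\psi(p,q)$ is the sum of $\phi_\ell(p)\overline{\phi_\ell(q)}$ over $k\in\Z$ and $|n|\le M$. By \eqref{decay}, the terms with $|k|>3M$ contribute $O(\delta^{10})$. Let $\LL$ be the set of remaining lines. Then $\#\LL\lesssim\delta^{-2}$, and their slopes lie in $[-1,1]$.

Call $\ell\in\LL$ \emph{heavy} if
\[
\mu_1(\ell^\Delta)\mu_2(\ell^\Delta)>\delta^{1+9\eps},
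\]
and \emph{light} otherwise. Let $\HH$ be the set of heavy lines. By \eqref{count} and \eqref{par},
\begin{equation}\label{H}
\#\HH\lesssim\delta^{-1-12\eps}.
\end{equation}
Accordingly, we write $K_\psi=K^{\rm light}+K^{\rm heavy}+O(\delta^{10})$.

\subsubsection{The light lines}

\begin{lem}\label{light}
Let $\mu$ be $\mu_1$ or $\mu_2$, and let $\sigma\ge\delta^{10}$. If $\LL'\subset\LL$ and $\mu(\ell^\Delta)\le\sigma$ for all $\ell\in\LL'$, then
\[
\int\Big|\sum_{\ell\in\LL'}c_\ell\phi_\ell\Big|^2d\mu\lesssim\delta^{-1/3-\eps}\sigma^{2/3}\sum_{\ell\in\LL'}|c_\ell|^2 .
\]
\end{lem}

The proof uses \cite[Theorem 4.2]{GIOW}, which takes the following form in our coordinates.

\begin{thm}[Refined decoupling]\label{dec}
Let $\LL'\subset\LL$, $\frac12\le|c_\ell|\le1$ and $N\ge1$. Let $Y\subset[-2,2]^2$ be a union of squares of the $\delta$-grid, each of which meets at most $N$ of the strips $\ell^{\Delta/2}$ with $\ell\in\LL'$. Then for every $\gamma>0$,
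\[
\int_Y\Big|\sum_{\ell\in\LL'}c_\ell\phi_\ell\Big|^6\,dt\,dy\lesssim_\gamma\delta^{1-\gamma}N^2\,\#\LL' .
\]
\end{thm}

Indeed, after a dilation by $R=\delta^{-2}$, the functions $\phi_\ell$ are wave packets for the parabola at scale $R$. Before the dilation, each satisfies $\int|\phi_\ell|^6\lesssim\delta$. The tubes in \cite{GIOW} may be taken thinner than our strips, so our hypothesis implies theirs.

\begin{proof}[Proof of Lemma \ref{light}]
Normalise so that $\sum|c_\ell|^2=1$. The coefficients smaller than $\delta^{10}$ contribute $O(\delta^{16})$. The others fall into $O(\log(1/\delta))$ dyadic classes. So it is enough to show that, when $\frac12\le|c_\ell|\le1$, the function $u:=\sum c_\ell\phi_\ell$ satisfies
\begin{equation}\label{lg}
\int|u|^2\,d\mu\lesssim\delta^{-1/3-\eps/2}\sigma^{2/3}\#\LL' .
\end{equation}

For a half-open grid square $Q$ of side $\delta$ with $\mu(Q)>0$, let $N(Q)$ be the number of $\ell\in\LL'$ with $3Q\subset\ell^\Delta$. Every $\ell\in\LL'$ for which $\ell^{\Delta/2}$ meets $3Q$ is counted. If $N(Q)=0$, then $u=O(\delta^{10})$ on $Q$ by \eqref{decay}.

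For dyadic $N\ge1$, let $Y_N$ be the union of the squares with $N\le N(Q)<2N$. Let $Y_N^*$ be the union of their triples. Double counting gives
\[
\mu(Y_N)\le\sigma N^{-1}\#\LL' .
\]

The function $u$ is $O(\delta^{-2})$ everywhere, and its Fourier transform is supported in a ball of radius $O(\delta^{-2})$. Hence $|u|^6\lesssim|u|^6*|\omega|$, where $\omega(z)=\delta^{-4}\omega_0(\delta^{-2}z)$ for a fixed Schwartz function $\omega_0$. By \eqref{mu},
\[
\sup_z\int|\omega(p-z)|\,d\mu(p)\lesssim\delta^{-2}.
\]
Moreover, $|\omega|$ has integral $O(\delta^{100})$ outside the ball of radius $\delta$. Theorem \ref{dec} now gives
\[
\int_{Y_N}|u|^6\,d\mu\lesssim\delta^{-2}\int_{Y_N^*}|u|^6\,dt\,dy+\delta^{50}\lesssim\delta^{-1-\eps}N^2\#\LL' .
\]
By H\"older's inequality,
\[
\int_{Y_N}|u|^2\,d\mu\lesssim\big(\sigma N^{-1}\#\LL'\big)^{2/3}\big(\delta^{-1-\eps}N^2\#\LL'\big)^{1/3}=\delta^{-(1+\eps)/3}\sigma^{2/3}\#\LL' .
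\]
Summing over the $O(\log(1/\delta))$ values of $N$ proves \eqref{lg}.
\end{proof}

Sort the light lines into $O(\log(1/\delta))$ classes according to the dyadic size of $\mu_1(\ell^\Delta)$. The lines with $\mu_1(\ell^\Delta)\le\delta^{10}$ form a single class. In each class we have $\mu_i(\ell^\Delta)\le\sigma_i$, for some $\sigma_1,\sigma_2\ge\delta^{10}$ with $\sigma_1\sigma_2\le2\delta^{1+9\eps}$.

The corresponding part of $K^{\rm light}$ is the kernel of $A_1A_2^*$, where $A_i$ maps a square-summable sequence $(c_\ell)$ to $\sum c_\ell\phi_\ell\in L^2(\mu_i)$. By Lemma \ref{light}, its norm is $\lesssim\delta^{-1/3-\eps}(\sigma_1\sigma_2)^{1/3}\lesssim\delta^{2\eps}$. Therefore
\begin{equation}\label{Kl}
\|K^{\rm light}\|_{L^2(\mu_2)\to L^2(\mu_1)}\lesssim\delta^\eps\le m .
\end{equation}

\subsubsection{The heavy lines}

Here we use no oscillation. Put $\mu_{12}:=\mu_1\times\mu_2$. We consider only pairs $(p,q)$ with $p\in J_1\times[-1,1]$ and $q\in J_2\times[-1,1]$. The second small set is
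\[
G:=\{(p,q):p,q\in\ell^\Delta\text{ for some }\ell\in\HH\}.
\]

\begin{lem}\label{crucial}
We have $\mu_{12}(G)\lesssim m^{1/3}$.
\end{lem}

Outside $G$, \eqref{decay} gives $K^{\rm heavy}=O(\delta^{10})$. For any pair $p=(t,y)$, $q=(s,y')$, summing \eqref{decay} in $k$ gives
\[
|K^{\rm heavy}(p,q)|\lesssim\sum_{n\in\Z}\big(1+|M(y-y')-n(t-s)|\big)^{-2}\lesssim\rho^{-1}.
\]
By Lemma \ref{crucial}, the Hilbert--Schmidt norm of $K^{\rm heavy}$ is $O(\rho^{-1}m^{1/6})$. Together with \eqref{Kl}, this proves \eqref{goal}. Only Lemma \ref{crucial} remains to be proved.

\subsubsection{Proof of Lemma \ref{crucial}}

Let $\ell_{pq}$ be the line through $p$ and $q$. By \eqref{mu} and the symmetry between $\mu_1$ and $\mu_2$, it is enough to bound the measure of
\[
G_1:=\{(p,q)\in G:\mu_1(\ell_{pq}^\alpha)\le m\}.
\]
For dyadic $r\in[\Delta,1]$, put
\[
B_r:=\{(p,q)\in G_1:\mu_2(\ell_{pq}^r)>\delta^{-3\eps}r^{1/2}\},\qquad G':=G_1\setminus\bigcup_rB_r .
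\]
We shall show that $\mu_{12}(B_r)\lesssim m^{1/2}$ and $\mu_{12}(G')\le\delta^\eps$. There are $O(\log\lambda)$ values of $r$, and $\delta^\eps\le m=\lambda^{-\eta}$. So these two bounds prove the lemma.

\medskip
\noindent{\bf The sets $B_r$.} If $r>\alpha/2$, then $\delta^{-3\eps}r^{1/2}>1$ and $B_r$ is empty. Let $r\le\alpha/2$. By the Cauchy--Schwarz inequality, $\mu_{12}(B_r)^2$ is at most the $\mu_1\times\mu_1\times\mu_2$ measure of the triples $(p,p',q)$ with $(p,q),(p',q)\in B_r$.

If the slopes of $\ell_{pq}$ and $\ell_{p'q}$ differ by at most $\alpha$, then $p'\in\ell_{pq}^\alpha$. By the definition of $G_1$, these triples have measure at most $m$.

For the other triples, round the slopes and intercepts of $\ell_{pq}$ and $\ell_{p'q}$ to the nearest points of $r\Z$. This gives lines $L_1,L_2\in\mathcal L_r$ whose slopes differ by at least $\alpha/2$, with
\[
p\in L_1^{2r},\qquad p'\in L_2^{2r},\qquad q\in L_1^{2r}\cap L_2^{2r}.
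\]
Both lines belong to
\[
\mathcal L':=\{L\in\mathcal L_r:\mu_2(L^{2r})>\delta^{-3\eps}r^{1/2}\}.
\]
By \eqref{count}, $\sum_{L\in\mathcal L'}\mu_1(L^{2r})\lesssim\rho^{-1}\delta^{3\eps}r^{-1/2}$. By \eqref{mu}, $\mu_2(L_1^{2r}\cap L_2^{2r})\lesssim r/\alpha$. So these triples have measure
\[
\lesssim\frac r\alpha\big(\rho^{-1}\delta^{3\eps}r^{-1/2}\big)^2\le\delta^{2\eps}\le m .
\]
Thus $\mu_{12}(B_r)\lesssim m^{1/2}$.

\medskip
\noindent{\bf The set $G'$.} We use a pigeonholing fact. Let $\nu$ be a measure on a set $Z\subset[-2,2]^d$, with total mass between $\delta^\eps/2$ and $1$. Suppose that every ball of radius $r\ge\Delta$ has measure at most $Ar^s$. Then
\begin{equation}\label{pig}
Z\text{ contains a }\big(\Delta,s,O(A\delta^{-\eps}\log(1/\delta))\big)\text{-set}.
\end{equation}
To see this, discard the $\Delta$-cubes of mass less than $\Delta^{d+1}$. Among the others, keep a class of cubes of comparable mass whose total mass is $\gtrsim\delta^\eps/\log(1/\delta)$. Choose one point of $Z$ in each of them, and retain a $\Delta$-separated subset of comparable cardinality.

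Suppose that $\mu_{12}(G')>\delta^\eps$. Put $G'(p):=\{q:(p,q)\in G'\}$. The set $Z$ of points $p$ with $\mu_2(G'(p))\ge\delta^\eps/2$ has $\mu_1(Z)\ge\delta^\eps/2$. By \eqref{mu} and \eqref{pig}, it contains a $(\Delta,1,\delta^{-2\eps})$-set $P$.

Fix $p\in P$. For each $q\in G'(p)$, take the first line $\ell\in\HH$ with $p,q\in\ell^\Delta$, in some fixed ordering of $\HH$, and let $v(q)$ be its slope. Then $v(q)$ is within $2\Delta/\rho$ of the slope of $\ell_{pq}$. Let $\nu$ be the image of $\mu_2|_{G'(p)}$ under $v$.

Let $I$ be an interval of length $r\ge\Delta$ that contains $v(q_0)$ for some $q_0\in G'(p)$. If $v(q)\in I$, then the slopes of $\ell_{pq}$ and $\ell_{pq_0}$ differ by at most $5r/\rho$. Both lines pass through $p$. Hence $q\in\ell_{pq_0}^{r'}$, where $r'$ is the dyadic number in $[5r/\rho,10r/\rho)$. If $r'\le1$, then $(p,q_0)\notin B_{r'}$, and so
\[
\nu(I)\le\delta^{-3\eps}(r')^{1/2}\lesssim\delta^{-7\eps/2}r^{1/2}.
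\]
If $r'>1$, this bound is trivial. By \eqref{pig}, the slopes of the lines $\ell\in\HH$ with $p\in\ell^\Delta$ contain a $(\Delta,\frac12,\delta^{-5\eps})$-set.

Since $\eps_0=20\eps$, we have $\delta^{-5\eps}\le\Delta^{-\eps_0}$. Theorem \ref{OS} therefore gives
\[
\#\HH\ge\delta^{-(1-\eps)(1+20\eps)}\ge\delta^{-1-18\eps}.
\]
For large $\lambda$ this contradicts \eqref{H}. Hence $\mu_{12}(G')\le\delta^\eps$. This proves Lemma \ref{crucial}, and with it Proposition \ref{bil} and Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{max}}\label{s3}

We follow the method of Brezis and Lieb \cite{BL}, which was used for restriction estimates in \cite{FVV}. Because of the supremum in $x$, we need the following one-sided version of their lemma.

\begin{lem}\label{BL}
If $f\in L^2(\R)$ and $e_n\to0$ weakly in $L^2(\R)$, then
\[
\|U(f+e_n)\|_{\End}\le\big(\|Uf\|_{\End}^4+\|Ue_n\|_{\End}^4\big)^{1/4}+o(1).
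\]
\end{lem}

\begin{proof}
Put $F(t):=\|Uf(t)\|_\infty$ and $R_n(t):=\|Ue_n(t)\|_\infty$. For $\Lambda\ge1$, let $\Omega:=[-\Lambda,\Lambda]^2$, and define
\[
F^\Lambda(t):=\|(\one_{\Omega^c}Uf)(t)\|_\infty,\qquad R_n^\Lambda(t):=\|(\one_\Omega Ue_n)(t)\|_\infty .
\]

First, $\|F^\Lambda\|_4\to0$ as $\Lambda\to\infty$. For $\hat f\in L^1\cap L^2$, this follows from the Riemann--Lebesgue lemma and dominated convergence. The general case follows by density and \eqref{str}.

Second, $\|R_n^\Lambda\|_2\to0$ as $n\to\infty$, for each fixed $\Lambda$. To prove this, split $e_n$ at a frequency $M\ge\Lambda$. Apply \eqref{TT} and Lemma \ref{small}(b) on each unit interval of time. By linearisation and density, the high frequencies contribute $O_\Lambda(M^{-1/4}\sup_n\|e_n\|_2)$ to $\|R_n^\Lambda\|_2$. The evolutions of the low frequency parts are equicontinuous, and they tend to zero pointwise by weak convergence. So they tend to zero uniformly on $\Omega$. Now let $n\to\infty$ and then $M\to\infty$.

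Fix $\beta>0$ and let $D_n:=\{R_n^\Lambda>\beta\}$. Then $|D_n|\to0$, and hence $\|F\one_{D_n}\|_4\to0$. For $t\in D_n$, we bound $|U(f+e_n)|$ by $F+R_n$. For $t\notin D_n$, we bound it by $F+\beta$ inside $\Omega$ and by $F^\Lambda+R_n$ outside $\Omega$. This gives
\[
\|U(f+e_n)(t)\|_\infty\le\max(F,R_n)+\beta\one_{[-\Lambda,\Lambda]}+F^\Lambda+F\one_{D_n}.
\]
Take $L^4$ norms and use $\max(F,R_n)^4\le F^4+R_n^4$. The lemma follows on letting $n\to\infty$, then $\beta\to0$, and then $\Lambda\to\infty$.
\end{proof}

Let $(f_n)$ be as in Theorem \ref{max}. By Theorem \ref{main}, $\Gamma(f_n)\gtrsim1$ for large $n$. After applying symmetries, we may therefore assume that $|\langle f_n,g_0\rangle|\gtrsim1$. A subsequence then converges weakly to some $f\ne0$.

Put $a:=\|f\|_2^2\in(0,1]$ and $e_n:=f_n-f$. Then $\|e_n\|_2^2\to1-a$, and Lemma \ref{BL} gives
\[
S^4\le S^4\big(a^2+(1-a)^2\big).
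\]
This forces $a=1$. So $f_n\to f$ in $L^2$ along the subsequence, and $\|Uf\|_{\End}=S$. \qed

\section{Proof of Theorem \ref{MT}}\label{s4}

For the lower bound, note that $|Ug_0|\gtrsim1$ on $[0,1]\times[-1,1]$. Given a line $\ell$, a suitable translation and modulation of $g_0$ has evolution of size $\gtrsim1$ at the points $(t,X(t))$ with $t\in E[\ell,1]$.

For the upper bound, we may assume that $m>0$, since otherwise $|E|=0$. By monotone convergence, we may also assume that $X$ is bounded on $E$. For $\Lambda\ge2$, each set $E[\ell,\Lambda]$ is covered by $O(\Lambda)$ sets of the form $E[\ell',1]$. Proposition \ref{key} with $\Lambda=2m^{-1/2}$ gives
\[
\|K\|_E\lesssim\Lambda^{-c}+(\Lambda m)^{1/2}\lesssim m^{c/2}+m^{1/4}.
\]
By \eqref{TT}, the theorem holds with $\kappa=\min(c/2,1/4)$. \qed

\end{document}
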